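# Exact asymptotics for the covering radius of a random translation surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** Masur, Rafi and Randecker bounded the expected covering radius of a unit area translation surface of genus $g$ by $20\sqrt{\log g/g}$. We determine this expected value asymptotically, uniformly over all strata, and we show that the covering radius has Gumbel fluctuations. As a consequence, we find the asymptotics of the expected diameter in the minimal stratum. The main step is a formula for the probability that flat regions of area of order $\log g/g$ embed at random points. It rests on a connectivity estimate for zippered rectangles, which is proved in the appendix.

## 1 Introduction

The covering radius $\operatorname{crad}(X)$ of a translation surface $X$ is the largest distance from a point of $X$ to the set of singularities. Motivated by Mirzakhani's work on random hyperbolic surfaces [Mi], Masur, Rafi and Randecker [MRR1] proved that its expected value on any stratum of unit area surfaces of large genus $g$ is at most $20\sqrt{\log g/g}$. They also gave a lower bound of order $g^{-1/2}$.

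Later work describes short saddle connections [MRR2], clusters of zeros [CM], and the Benjamini–Schramm limit at scale $g^{-1/2}$ [BRV]. These limit theorems do not determine the covering radius, which depends on events of probability less than $1/g$ at a given point. We know of no published improvement of the bounds in [MRR1].

Let $\kappa=(k_1,\dots,k_\ell)$ be a partition of $2g-2$ into positive integers. Equip the stratum $\mathcal H_1(\kappa)$ with the Masur–Veech probability measure, and put
$$N=\sum_i(k_i+1)=2g-2+\ell .$$
All limits are taken as $g\to\infty$ and are uniform in $\kappa$. We write $\gamma$ for Euler's constant.

**Theorem 1 (Expected covering radius).** *We have*
$$\mathbb E_{\mathcal H_1(\kappa)}(\operatorname{crad})=\sqrt{\frac{\log N+\log\log N+\gamma+\frac{\pi^2}{2}+o(1)}{\pi N}} .$$

So the order $\sqrt{\log g/g}$ is correct in every stratum. The constant in front of it ranges from $1/\sqrt{4\pi}$ in the principal stratum to $1/\sqrt{2\pi}$ in the minimal stratum.

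**Theorem 2 (Limit law).** *For every $t\in\mathbb R$,*
$$\mathbb P_{\mathcal H_1(\kappa)}\big(\pi N\operatorname{crad}^2\le \log N+\log\log N+t\big)\longrightarrow e^{-e^{-t}} .$$

This is the law found by Janson [J] for $N$ independent points on a flat torus. Its mean is $\gamma$. The additional term $\pi^2/2$ in Theorem 1 comes from surfaces with a long thin cylinder. These have probability of order $1/\log g$, so they are invisible in Theorem 2.

**Theorem 3 (Expected diameter).** *We have*
$$\mathbb E_{\mathcal H_1(2g-2)}(\operatorname{diam})=(1+o(1))\sqrt{\frac{2\log g}{\pi g}} .$$

*Remark (Disconnected strata).* As in [MRR1], the theorems concern whole strata. They say nothing about the hyperelliptic components, whose volume is negligible.

The proof goes as follows. We place vertical segments at random points and cut the surface into the zippered rectangles of Veech [V]. Given the heights of the rectangles, the widths form a random circulation on a directed graph, with a log-concave law. Up to small errors, a region embeds when this circulation exceeds given thresholds. The logarithmic derivative of the probability of this event is the area of the region, plus an error described by a potential on the graph. If the graph has no small cuts and the rectangles are thin, then the potential is nearly constant. This gives Theorem 4.2, from which we obtain Theorem 2 by the method of moments. Cylinders are treated separately.

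Small cuts are excluded in the appendix by comparing volumes of strata. The idea of deriving expansion from volume asymptotics is taken from [Mi], and the division into disks and cylinders from [MRR1].

## 2 Three types of rectangle decompositions

Singularities are labelled, $\Sigma$ denotes their set, and $m_i=k_i+1$. The stratum $\mathcal H(\kappa)$ has complex dimension $N+1$. Let $A$ be the area, and let $\mu$ be Lebesgue measure in period coordinates, normalized by the integer lattice.

On $\mathcal H(\kappa)$ and on the related spaces below, *mass* means the integral of $e^{-A}$ against lattice-normalized Lebesgue measure. Let $Z=Z(\kappa)$ be the mass of $\mathcal H(\kappa)$ and put $\mathbb P=e^{-A}\mu/Z$. A $\mathbb P$-random surface is a Masur–Veech random surface of area one scaled by $\sqrt A$, where $A$ is independent of it and has the Gamma$(N+1)$ law. We use $\mathbb P$ until Section 7.

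We need two results on large genus. The first is [A, Theorem 1.4], which states that $2(N+1)\,\mu(A\le1)=4\prod m_i^{-1}(1+O(1/g))$. Equivalently,
$$Z(\kappa)=\frac{2\,N!}{\prod m_i}\,\big(1+O(1/g)\big).\tag{1}$$
Adding a marked point multiplies $Z$ by $N+1$. So (1) remains true when some $m_i$ equal $1$, and it holds as an upper bound for $g=1$.

The second is [CMSZ, Theorem 1.5]. On $\mathcal H_1(\kappa)$, the expected sum of the areas of the cylinders of circumference at most $w$ is $c_{\rm area}\pi w^2$, where $c_{\rm area}=\frac12+O(1/g)$. Increasing the area of a given cylinder by a constant, by stretching it, is a shear in period coordinates. Hence the area of a cylinder is exponentially distributed under $\mathbb P$ (compare [Vo]). The expected number of cylinders with circumference in $dw$ and area in $da$ is therefore
$$2\pi c_{\rm area}\,w\,e^{-a}\,dw\,da.\tag{2}$$
Moreover, with or without marked points,
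$$\operatorname{mass}\{(X,x): x\text{ lies on a regular closed geodesic of length}\le w\}=O(w^2)\,Z.\tag{3}$$

Fix $q\ge1$. The space of tuples $(X,x_1,\dots,x_q)$ with $x_i\in X$ has mass $N_qZ$, where $N_q=(N+1)\cdots(N+q)$. Let $\mathbb P_q$ be the corresponding probability measure. The event $A>2N$ has exponentially small probability. Outside it, the law of $(X,x_i)$ is bounded by a constant multiple of $\mathbb P_1$.

Let $J_i$ be the vertical segment of length $1$ centered at $x_i$, and let $J=\bigcup J_i$. Let $\Sigma'$ consist of $\Sigma$ and the endpoints of the $J_i$. Almost surely the $J_i$ are disjoint and no horizontal segment has both ends in $\Sigma'$.

Draw all horizontal rays from $\Sigma'$ until they meet $J$, and call these segments *separatrices*. They cut $X\setminus J$ into $n=N+3q$ rectangles. Each horizontal side of a rectangle contains exactly one point of $\Sigma'$. It consists of two separatrices, or of one if that point is a corner. The rectangles along one side of one $J_i$, read upwards, form a *list*. Each rectangle is in one right list and one left list. The *type* of the decomposition consists of these $2q$ lists and the labels of the singularities.

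Define a directed graph $\Gamma$ whose $2n$ vertices are the top and bottom sides of the rectangles. Each rectangle is an edge from its bottom side to its top side. Each separatrix is an edge from the top side containing it to the bottom side containing it. All degrees are at most $3$.

Let $\tau_e$ be the horizontal length of the edge $e$ and $\lambda_e$ its height, so that $\lambda_e=0$ for separatrices. Then $\tau$ is a positive *circulation*: at each vertex, inflow equals outflow. In particular $\Gamma$ is strongly connected. Also
$$A=\langle\lambda,\tau\rangle,\qquad \sum_e\lambda_e=q.$$

In a rectangle $v$, the segment from the lower to the upper point of $\Sigma'$ has holonomy $(\zeta_v,\lambda_v)$. Along each list, the $\lambda_v$ sum to $1$ and the $\zeta_v$ sum to $0$. The proper partial sums of the $\zeta_v$ are the lengths of the separatrices, with sign $+$ in right lists and $-$ in left lists.

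These segments cut $X$ into polygons, so they generate $H_1(X,\Sigma';\mathbb Z)$. The matrix of the $2q$ list equations is the incidence matrix of a bipartite graph, hence totally unimodular. Its rank is $2q-1$, by a dimension count. So for a suitable set $\mathcal B$ of $2q-1$ rectangles,
$$d\mu\,dx_1\cdots dx_q=\prod_{v\notin\mathcal B}d\zeta_v\,d\lambda_v.\tag{4}$$

Call $T=(\text{type},\lambda)$ the *pattern*. For a given pattern, every positive circulation defines a surface. Thus, **given $T$, the vector $\tau$ has density proportional to $e^{-\langle\lambda,\tau\rangle}$ on the cone of positive circulations.**

**Definition 2.1 (Poorly connected, coarse, and fine patterns).** Let $K\ge1$ and $\varepsilon_0=(\log N)^{-12}$. We call $(\Gamma,\lambda)$ *$K$-connected* if the following holds. Whenever the edges leaving a vertex set $U$ are exactly $b\le N^{1/3}$ rectangles, all of height at least $N^{-2}$, we have
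$$\min(|U|,|U^c|)\le Kb.$$
A pattern is

- *poorly connected* if it is not $K$-connected,
- *coarse* if it is $K$-connected and $\max\lambda_e>\varepsilon_0$,
- *fine* if it is $K$-connected and $\max\lambda_e\le\varepsilon_0$.

The following is proved in the appendix.

**Proposition 2.2 (Measure of poorly connected patterns).** *For all $q$ and $M$ there is $K$ such that, for large $g$, the pattern is $K$-connected with $\mathbb P_q$-probability at least $1-N^{-M}$.*

## 3 The well-connected case

In this section $(\Gamma,\lambda)$ is $K$-connected, $g$ is large, and constants depend only on $q$ and $K$. For a function $\varphi$ on the vertices, put $d\varphi(e)=\varphi(\text{head of }e)-\varphi(\text{tail of }e)$.

**Lemma 3.1 (Potentials are nearly constant).** *Let $\varphi$ have median $0$ and satisfy $d\varphi\ge-\lambda$. Let $\beta(\sigma)$ be the number of vertices with $|\varphi|>\sigma$.*

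1. *If $\sum\lambda_e\le q$, then $\beta(\sigma)\le C/\sigma$ for $\sigma\ge N^{-1/4}$.*
2. *Let $N^{-1/4}\le\varepsilon\le1$ and $j\in\{0,1\}$. Suppose that, apart from $j$ rectangles, the heights are at most $\varepsilon$ and have sum at most $q$. Then $\beta(C\varepsilon\log(2/\varepsilon))\le Cj$.*

*Proof.* We bound $U_s=\{\varphi>s\}$ for $s\ge0$. Negative values are handled by changing the sign of $\varphi$ and reversing all edges.

An edge $e$ leaves $U_s$ for an interval of levels $s$ of length at most $\lambda_e$. In particular, separatrices never leave $U_s$. Discard the levels at which a rectangle of height less than $N^{-2}$ leaves. These have measure at most $2/N$. At any other level, let $b(s)$ be the number of leaving edges. Since $U_s$ contains at most half of the vertices, $|U_s|\le Kb(s)$ whenever $b(s)\le N^{1/3}$.

In case 1 we have $\int b\le q$. So some remaining level in $[0,\sigma]$ has $b\le2q/\sigma$, and $|U_\sigma|\le 2Kq/\sigma$.

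In case 2 the same argument gives $|U_\varepsilon|\le K(2q/\varepsilon+1)$. For $s\ge\varepsilon$, choose a remaining level $s'\in(s+\varepsilon,s+2\varepsilon)$. Distinct rectangles share no vertex, so $b(s')\le|U_{s'}|\le N^{1/3}$. With at most $j$ exceptions, the heads of the leaving edges lie in $U_s\setminus U_{s'}$. Hence $|U_s|\ge(1+1/K)|U_{s+2\varepsilon}|-j$, that is,
$$|U_{s+2\varepsilon}|-Kj\le(1+1/K)^{-1}\big(|U_s|-Kj\big).$$
After $O(\log(2/\varepsilon))$ steps we have $|U_s|<Kj+1$. ∎

For a real vector $z$ indexed by the edges, let $\partial z$ be its inflow minus its outflow at each vertex. Put
$$F(z)=-\log\int_{\tau\ge z}e^{-\langle\lambda,\tau\rangle}\,d\tau ,$$
where $\tau$ runs over circulations. For $z\ge0$ we have $\mathbb P_q(\tau\ge z\mid T)=e^{F(0)-F(z)}$.

**Lemma 3.2 (Conditional estimates).** *Let $N^{-1/4}\le\varepsilon\le1$. In parts 1 and 2, assume $\sum\lambda_e\le q$ and $\|\partial z\|_1\le\Delta\le\sqrt N$.*

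1. *We have $F(z)-F(0)\ge\langle\lambda,z\rangle-C\sqrt\Delta$.*
2. *If $\max\lambda_e\le\varepsilon$, then $|F(z)-F(0)-\langle\lambda,z\rangle|\le C\Delta\,\varepsilon\log(2/\varepsilon)$.*
3. *There is $C_1\ge3$ with the following property. Suppose that the heights other than $\lambda_v$ are at most $\varepsilon$ and have sum at most $q$, and that $\lambda_v\ge C_1\varepsilon\log(2/\varepsilon)$. Then the mean of $\tau_v$, for the density proportional to $e^{-\langle\lambda,\tau\rangle}$ on positive circulations, is at most $C_1/\lambda_v$.*

*Proof.* The function $F$ is finite and nondecreasing. It is convex by Prékopa's theorem that marginals of log-concave functions are log-concave [P]. For every circulation $f$ we have $F(z+f)=F(z)+\langle\lambda,f\rangle$.

Let $\psi$ be a subgradient of $F$ at a point $z$. By these properties, $\psi\ge0$ and $\psi-\lambda$ is orthogonal to all circulations. Thus
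$$\psi=\lambda+d\varphi$$
for a function $\varphi$ as in Lemma 3.1.

Let $\bar\tau$ be the mean of the law restricted to $\tau\ge z$. By the subgradient inequality, the event $\tau_e>z_e+u$ has probability at most $e^{-\psi_eu}$ under this law. Integrating in $u$ gives
$$\psi_e(\bar\tau_e-z_e)\le1.\tag{5}$$

Write $\varphi=\varphi_0+\varphi_1$, where $\varphi_0=\max(-\sigma,\min(\varphi,\sigma))$. Then $d\varphi_1\le\max(d\varphi,0)\le\psi$, and $d\varphi_1$ is nonzero on at most $3\beta(\sigma)$ edges. By (5), and because $\bar\tau$ is a circulation,
$$\langle(d\varphi_1)^+,\bar\tau-z\rangle\le3\beta(\sigma),\qquad\langle d\varphi_1,\bar\tau\rangle=0.\tag{6}$$

Now take subgradients $\psi^t$ at the points $tz$, so that $F(z)-F(0)=\int_0^1\langle\psi^t,z\rangle\,dt$. At $tz$, (6) gives $t\langle d\varphi_1,z\rangle\ge-3\beta(\sigma)$. Summation by parts gives $|\langle d\varphi_0,z\rangle|\le\sigma\Delta$. With $\sigma=(t\Delta)^{-1/2}$ and Lemma 3.1(1), we get
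$$\langle\psi^t,z\rangle\ge\langle\lambda,z\rangle-C\sqrt{\Delta/t}.$$
Integrating proves part 1.

In part 2, Lemma 3.1(2) gives $\|\varphi\|_\infty\le C\varepsilon\log(2/\varepsilon)$, so summation by parts suffices.

For part 3, take $z=0$ and $\sigma=C\varepsilon\log(2/\varepsilon)$, so that $\beta(\sigma)\le C$. By (6), $\langle(d\varphi_1)^-,\bar\tau\rangle\le3C$. Also $\lambda_v\le\psi_v+2\sigma+(d\varphi_1(v))^-$. Multiplying by $\bar\tau_v$ and using (5) gives $(\lambda_v-2\sigma)\bar\tau_v\le1+3C$. ∎

**Definition 3.3 (Regions).** A *region* of height $h$ is an open set
$$\Omega=\{(s,y):|y|<h/2,\ -f^-(y)<s<f^+(y)\},\qquad f^\pm>0 .$$
Extend $f^\pm$ by zero. The *size* of $\Omega$ is $h$ times the sum of the total variations of $f^+$ and $f^-$. It is at least the area $|\Omega|$. The disk $D_r$ of radius $r$ has size $8r^2$.

For $x\in X$, let $\iota_x(s,y)$ be the point reached from $x$ by moving vertically by $y$ and then horizontally by $s$, provided that no singularity is met. For regions $\Omega=(\Omega_1,\dots,\Omega_q)$, let $\operatorname{Imm}(\Omega)$ be the event that each $\iota_{x_i}$ is defined on $\Omega_i$. Let $\operatorname{Emb}(\Omega)$ be the event that, in addition, these maps are injective and have disjoint images.

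We only use tuples of regions of a common height. The diagonal subgroup of $\mathrm{SL}(2,\mathbb R)$ preserves $\mathbb P_q$, areas and sizes, so we may take this height to be $1$.

Define the *threshold vector* $z(\Omega)$ as follows.

- If a separatrix meets $J_i$ at height $y$ from the right, its entry is $f_i^+(y)$. If it does so from the left, its entry is $f_i^-(y)$.
- If a rectangle runs from an interval $I\subset J_i$ on its left to an interval $I'\subset J_j$ on its right, its entry is the average of $f_i^+$ on $I$ plus the average of $f_j^-$ on $I'$.

At either horizontal side of such a rectangle, $|\partial z(\Omega)|$ is at most the oscillation of $f_i^+$ on $\bar I$ plus that of $f_j^-$ on $\bar I'$. So if all sizes are at most $\Delta$, then
$$\langle\lambda,z(\Omega)\rangle=\sum_i|\Omega_i|,\qquad\|\partial z(\Omega)\|_1\le2q\Delta.\tag{7}$$

**Corollary 3.4 (A first bound for embeddings).** *For regions of height $1$ and size at most $\Delta\le N^{1/3}$, and a $K$-connected pattern $T$,*
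$$\mathbb P_q(\operatorname{Emb}(\Omega)\mid T)\le\exp\Big(-\sum|\Omega_i|+C\sqrt\Delta\Big).$$

*Proof.* By Lemma 3.2(1) and (7), it suffices to show that $\operatorname{Emb}(\Omega)$ implies $\tau\ge z(\Omega)$. The images of the regions contain no singularity. They contain no endpoint of any $J_j$ either, since otherwise nearby points of $J_j$ would be covered twice. This gives the inequality for separatrices. On each horizontal segment crossing a rectangle, the parts covered from the left and from the right are disjoint. Averaging gives the inequality for rectangles. ∎

## 4 The fine case

We first show that coarse patterns are rare enough to absorb the loss in Corollary 3.4.

**Lemma 4.1 (Measure of coarse patterns).** *For large $g$,*
$$\mathbb P_q(\max\lambda_e>\varepsilon_0)\le\exp\big(-(\log N)^{2/3}\big).$$

*Proof.* Put $\alpha=(\log N)^{3/4}$, and call a rectangle *tall* if its height exceeds $\varepsilon_0$.

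*Tall rectangles of area greater than $\alpha$.* The left side of such a rectangle contains a dyadic subinterval of some $J_i$ of at least a quarter of its length. The Euclidean rectangle of area $\alpha/4$ to the right of this subinterval is then embedded. There are $O(1/\varepsilon_0)$ possible subintervals. Moving $x_i$ by a fixed vertical and horizontal displacement preserves $\mathbb P_q$. So Corollary 3.4 and Proposition 2.2, with one base point, bound the probability by
$$O(1/\varepsilon_0)\big(e^{-\alpha/4+C\sqrt\alpha}+N^{-1}\big)\le e^{-\alpha/5}.$$

*Tall rectangles of area at most $\alpha$ joining $J_i$ to $J_j$, with $j\ne i$.* Here $x_j$ is within vertical distance $1$ of one of $O(1/\varepsilon_0)$ horizontal segments of length $\alpha/\varepsilon_0$ determined by $x_i$. This has probability $O(\alpha\varepsilon_0^{-2}/N)$.

*Tall rectangles joining $J_i$ to itself.* Such a rectangle lies in a rectangle of the decomposition for $J_i$ alone, so we may take $q=1$. Let $v$ be the tallest rectangle and $\varepsilon=\lambda_v\in(\varepsilon_0,1]$. By the first case and Proposition 2.2, we may assume that $\tau_v\le\alpha/\varepsilon$ and that the pattern is $K$-connected.

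Let $\Phi(s)$ be the integral $\int_{\tau>0}e^{-\langle\lambda,\tau\rangle}d\tau$ with $\lambda_v$ replaced by $s\ge\varepsilon$. This replacement preserves $K$-connectedness. Put $s_0=C_1\varepsilon\log(2/\varepsilon)\in[\varepsilon,C_1]$. By Lemma 3.2(3), $-\Phi'(s)/\Phi(s)\le C_1/s$ for $s\ge s_0$. Hence
$$\int_{\tau>0,\ \tau_v\le\alpha/\varepsilon}e^{-\langle\lambda,\tau\rangle}d\tau\le e^{s_0\alpha/\varepsilon}\,\Phi(s_0)\le\Big(\frac2{\varepsilon_0}\Big)^{C_1\alpha}\Big(\frac{C_1+1}{\varepsilon_0}\Big)^{C_1}\Phi(\varepsilon+C_1).$$
The factor in front of $\Phi(\varepsilon+C_1)$ is $N^{o(1)}$. At height $\varepsilon+C_1$ the mean of $\tau_v$ is at most $1$, so at least half of $\Phi(\varepsilon+C_1)$ comes from $\tau_v\le2$.

Adding $C_1$ to $\lambda_v$ produces the decomposition of a pair $(X',x')$ in the same stratum, with respect to a segment of length $C_1+1$. This operation preserves Lebesgue measure, by (4) with $\mathcal B=\{v\}$. It is injective because $v$ remains the tallest rectangle.

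Both vertical sides of $v$ now contain the midpoint $x'$, at heights in $v$ that differ by at most $1$. If $\tau_v\le2$, then $x'$ lies on a regular closed geodesic of length at most $3$. By (3), the probability in question is at most $N^{-1+o(1)}$. ∎

From now on, $\eta=(\log N)^{-10}$.

**Theorem 4.2 (Probability of an embedding).** *Fix $q$ and $B$. Let $\Omega_i\subset\Omega_i'$, for $1\le i\le q$, be regions of a common height and of size at most $B\log N$. Put $a=\sum|\Omega_i|$ and $a'=\sum|\Omega_i'|$. Then, for large $g$,*
$$|\mathbb P_q(\operatorname{Emb}(\Omega))-e^{-a}|\le\eta e^{-a},\qquad \mathbb P_q(\operatorname{Emb}(\Omega)\cap\operatorname{Imm}(\Omega'))\le e^{-a'}+\eta e^{-a}.$$

*Proof.* Choose $K$ from Proposition 2.2 with $M=qB+1$. Then poorly connected patterns contribute $o(\eta)e^{-a}$. So do coarse patterns, by Corollary 3.4 and Lemma 4.1. Fine patterns have probability $1-o(\eta)$.

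Let $T$ be fine. If $z\ge0$ and $\|z-z(\Omega)\|_1=O(\log N)$, then (7) and Lemma 3.2(2) give
$$\mathbb P_q(\tau\ge z\mid T)=(1+o(\eta))\,e^{-a}.\tag{8}$$
The same holds with $\Omega'$ and $a'$.

For the lower bound, replace the averages in $z(\Omega)$ by suprema. The resulting vector $z$ is covered by (8). If $\tau>z$, the regions meet no singularity and do not overlap inside any rectangle. An overlap would be an open set, so there is none. Thus $\operatorname{Emb}(\Omega)$ holds.

For the upper bound, start with $z(\Omega')$. Set the entries of the $4q$ separatrices issuing from endpoints of $J$ to zero. Then give each rectangle the sum of the entries on its bottom side. This changes the vector by $O(\log N)$ in norm, and $\operatorname{Imm}(\Omega')$ implies $\tau\ge z$ for the new vector $z$. So (8) gives the second assertion. Taking $\Omega'=\Omega$ completes the first. ∎

## 5 The cylinder case

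Put
$$\rho(x)=d(x,\Sigma),\qquad R=\max\rho,\qquad r_t=\sqrt{(\log N+\log\log N+t)/\pi}.$$
Let $\operatorname{Cyl}(r)$ be the event that, for some point $p$ with $\rho(p)>r$, the immersed disk of radius $r-1/r$ around $p$ is not embedded.

**Lemma 5.1 (Measure of $\operatorname{Cyl}(r)$).** *Uniformly for $r\ge r_0/2$,*
$$\mathbb P(\operatorname{Cyl}(r))\le\frac{\pi+o(1)}{4r^2}.$$

*Proof.* Suppose that two points of the smaller disk have the same image, and choose their difference $u$ as short as possible. The immersion of $D_r$ agrees with its translate by $u$ wherever both are defined. So every chord parallel to $u$ and longer than $w=|u|$ covers a closed geodesic. This gives a cylinder of circumference $w<2r-2/r$ and height at least $\sqrt{4r^2-w^2}$. By (2), the expected number of such cylinders is
$$2\pi c_{\rm area}\int_0^{2r-2/r}w\,e^{-w\sqrt{4r^2-w^2}}\,dw .$$
The range $w\ge r$ contributes $O(r^2e^{-2r})$. On the rest, substitute $a=2rw$ and use dominated convergence. ∎

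**Proposition 5.2 (Existence of a long cylinder).** *Uniformly for $r\ge r_0$,*
$$\mathbb P(R>r)\ge\frac{\pi-o(1)}{4r^2}.$$

*Proof.* A cylinder of height greater than $2r$ forces $R>r$. We apply the second moment method to such cylinders. The first moment below is the multiplicity one count of [EMZ] and of Zorich's appendix to [A]. We derive it in a form that also bounds the second moment.

Call a cylinder *simple* if its boundary circles are two distinct closed saddle connections and no other saddle connection is parallel to it. Let $\mathcal C_w$ be the space of pairs $(X,C)$, where $C$ is a simple horizontal cylinder of circumference $w$. Its measure is $e^{-A}$ times Lebesgue measure in the remaining periods. For a rotation invariant function $f\ge0$, polar coordinates for the holonomy of the unoriented core curve give
$$Z\cdot\mathbb E\sum_{C\text{ simple}}f(X,C)=\int_0^\infty\pi w\Big(\int_{\mathcal C_w}f\Big)dw.\tag{9}$$
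On $\mathcal C_w$ the area of $C$ is exponentially distributed. Scaling the imaginary parts of the periods shows that $A$ has mean $N$.

*Removing the cylinder.* Consider triples $(X,C,x)$ for which the unit vertical segment $J$ centered at $x$ misses $\bar C$. The horizontal foliation of $X\setminus\bar C$ has no saddle connections, so this surface decomposes into rectangles as in Section 2. The only change is that one top side contains the lower circle of $C$, and one bottom side contains the upper circle. Thus $\tau$ is a positive flow on $\Gamma$ with a sink and a source of strength $w$.

The graph $\Gamma$ is still strongly connected. Indeed, each of the two lists is a directed path through all vertices. They have no common proper initial set of rectangles, as this would give a further horizontal segment with both ends in $\Sigma'$.

Let the lower and upper circles contain the singularities $i$ and $j$. Shrinking the two circles to points gives the type of a closed surface in a stratum $\kappa_{ij}$ of genus $g-1$. Its numbers $m'$ are obtained by lowering $m_i$ by one and then $m_j$ by one. The type comes with one of $m_i'$ top sides and one of $m_j'$ bottom sides distinguished. Conversely, every type in $\kappa_{ij}$ with such a choice of sides arises in this way, with the same range of $\lambda$. By (1),
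$$\sum_{i,j}m_i'm_j'Z(\kappa_{ij})=(1+o(1))\,Z\,\frac{\sum_{i\ne j}m_im_j+\sum_im_i(m_i-2)}{N(N-1)}=(1+o(1))Z.\tag{10}$$

The variables $\lambda$, $\tau$ and the twist and height $H$ of $C$ describe the triples and carry the same integer lattice as the periods. The last two variables contribute the factor $w\int_0^\infty e^{-wH}dH=1$.

Adding $w$ along a fixed simple directed path from the source to the sink turns positive circulations into positive flows of the above kind. Adding $w$ along such a path from the sink to the source turns these flows into positive circulations. Both maps are translations, and both increase $\langle\lambda,\tau\rangle$ by at most $w$.

By the first map and (10), the triples have mass at least $(1-o(1))e^{-w}(N-1)Z$. Their mass is also at most $N$ times that of $\mathcal C_w$. Therefore
$$\operatorname{mass}(\mathcal C_w)\ge(1-o(1))\,e^{-w}Z.\tag{11}$$

*The two moments.* Fix $L>1$. Let $Y$ count the simple cylinders of height greater than $2r$ and area in $[1/L,L]$. Their circumferences are at most $\varepsilon=L/(2r)$. By (9) and (11),
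$$\mathbb EY\ge(1-o(1))\frac{\pi}{8r^2}\int_{1/L}^La^2e^{-a}\,da .$$

Let $C\ne C'$ both be counted, with $C$ horizontal. They are disjoint, because their heights exceed their circumferences. The points $x\in C'$ at distance more than $1$ from its boundary have area at least $1/(2L)$. For almost every such triple, the decomposition has a rectangle of height at least $1-\varepsilon$ and width at most $\varepsilon$.

After the second map above, this rectangle has width at most $2\varepsilon$. So the base point of the resulting closed surface lies on a closed geodesic of length at most $3\varepsilon$. By (3) and (10), these triples have mass $O(\varepsilon^2)Z$. Now (9) gives $\mathbb E\,Y(Y-1)=O(L\varepsilon^4)=o(r^{-2})$.

Since $\mathbb P(Y>0)\ge\mathbb EY-\mathbb E\,Y(Y-1)$, the proposition follows on letting $L\to\infty$. ∎

## 6 The disk case

Let $\mathcal E_s=\operatorname{Emb}(D_s,\dots,D_s)$. Write $x+u$ for the endpoint of the straight segment from $x$ with holonomy $u$. Put
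$$\Lambda_s(x)=\{u\in D_{2s}:\rho(x)\ge s,\ \rho(x+u)\ge s\}.$$
If $\rho(x),\rho(y)\ge s$ and $d(x,y)<2s$, then a shortest path from $x$ to $y$ misses $\Sigma$. So $y=x+u$ for some $u\in\Lambda_s(x)$ with $|u|=d(x,y)$.

**Lemma 6.1 (Overlapping disks).** *Let $s^2\asymp\log N$ and $s\le s'\le2s$. Under $\mathbb P_q(\,\cdot\mid\mathcal E_s)$, the expected area of $\Lambda_{s'}(x_1)$ is $O(s^{-2})$. The expected area of its part in $L/s\le|u|\le2s'-1/s$ is at most $s^{-2}\big(O(e^{-L/2})+o(1)\big)$.*

*Proof.* Fix $u$. By rotation invariance we may assume that it is horizontal. Add to $D_{s'}$ the horizontal chords of $D_{s'}+u$ that meet it, and intersect with the band $|y|<s$. The result is a region $\Omega_1'\supset D_s$ of area at least $\pi s^2+\frac12|u|\sqrt{4s'^2-|u|^2}$. It is immersed at $x_1$ if $u\in\Lambda_{s'}(x_1)$. By Theorem 4.2, the conditional probability of this is at most
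$$2\exp\Big(-\tfrac12|u|\sqrt{4s'^2-|u|^2}\Big)+2\eta .$$
The exponential is at most $\exp(-\frac{\sqrt3}2s|u|)$ for $|u|\le s'$, and at most $\exp(-\frac12s^{3/2}\sqrt{2s'-|u|})$ otherwise. Integrating in $u$ gives both claims. ∎

Fix $t\in\mathbb R$, and put $r=r_t$, $\delta=1/r$ and $s=r-3\delta$. On $\mathcal E_s$ define the $1$-Lipschitz functions
$$G_i(u)=r\big(\rho(x_i+\delta u)-r\big),\qquad|u|<rs.$$
Let $\{(\theta_j,\xi_j)\}$ be a Poisson process of unit intensity on $[0,2\pi)\times(-3,\infty)$. With $e_\theta=(\cos\theta,\sin\theta)$, put
$$G(u)=\min_j\big(\xi_j-\langle u,e_{\theta_j}\rangle\big).$$
This is the classical local picture of an uncovered spot in a random covering of the plane [H].

**Lemma 6.2 (Shape of a maximum).** *Under $\mathbb P_q(\,\cdot\mid\mathcal E_s)$, the functions $G_1,\dots,G_q$ converge in law, locally uniformly, to independent copies of $G$. The concave function $G$ almost surely has a unique maximizer $u^*$, and*
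$$\mathbb P\big(|u^*|<1,\ G(u^*)>0\big)=\pi^2e^{-6\pi}.$$

*Proof.* Consider finitely many conditions $G_i(u_j)\ge c_j$. They say that the union $W$ of $D_s$ and the disks $\delta u_j+D_{r+\delta c_j}$ is immersed at $x_i$. In polar coordinates,
$$|W|=\pi s^2+I+o(1),\qquad I=\int_0^{2\pi}\Big(3+\max_j\big(c_j+\langle u_j,e_\theta\rangle\big)\Big)^+d\theta .$$
The same conditions for $G$ have probability $e^{-I}$.

We approximate $W$ from both sides. Adding to $D_s$ only those horizontal chords of the disks that cross its vertical diameter gives a region inside $W$ of height $2s$. Extending all horizontal chords to the vertical axis and thickening slightly gives a region containing $W$, whose height can be chosen independently of $i$. Both have area $|W|+o(1)$ and size $O(r^2)$. Apply the second assertion of Theorem 4.2 to the inner regions and the first to the outer ones. This gives joint convergence of the finite-dimensional distributions. Tightness follows from the Lipschitz property.

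Almost surely $G$ tends to $-\infty$ and is maximal at a single point, where exactly three of the affine functions are active. Their directions span an acute triangle inscribed in the unit circle. The map from the position $u$ and the value $c$ of the maximum to the three numbers $\xi_j=c+\langle u,e_{\theta_j}\rangle$ has Jacobian twice the area of this triangle. This equals $\sin\alpha_1+\sin\alpha_2+\sin\alpha_3$, where the $\alpha_j\in(0,\pi)$ are the central angles. Its integral over unordered acute triples is
$$\tfrac16\cdot2\pi\cdot2\cdot3\int_0^\pi\alpha\sin\alpha\,d\alpha=2\pi^2 .$$
For $|u|<1$ and $c>0$, no other affine function is below $c$ at $u$ with probability $e^{-2\pi(c+3)}$. The Mecke formula for the Poisson process now gives the value $\pi\cdot2\pi^2\int_0^\infty e^{-2\pi(c+3)}dc=\pi^2e^{-6\pi}$. ∎

Call $p\in X$ a *peak* if $\rho(p)>r$ and $p$ maximizes $\rho$ on $B(p,\delta)$. Choose measurably a maximal $2\delta$-separated set $\mathcal P$ of peaks. It is nonempty exactly when $R>r$. For each $p\in\mathcal P$, choose independently a uniform point $x_p\in B(p,\delta)$.

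Let $S'$ count the $p\in\mathcal P$ for which $D_s$ embeds at $x_p$. Let $S$ count those for which, in addition, $B(x_p,2s+\delta)$ contains no other point of $\mathcal P$. The disks counted by $S$ are pairwise disjoint.

**Theorem 6.3 (Number of peaks).** *The variable $S$ converges in law to a Poisson variable of mean $e^{-t}$, and $\mathbb P(R\le r_t)\to e^{-e^{-t}}$.*

*Proof.* Let $\mathcal G$ be the event that, for every $i$, the ball $B(x_i,2s+\delta)$ contains exactly one point of $\mathcal P$, and this point lies in $B(x_i,\delta)$. Then
$$\mathbb E\,S(S-1)\cdots(S-q+1)=\frac{N_q}{(\pi\delta^2)^q}\,\mathbb P_q(\mathcal E_s)\,\mathbb P_q(\mathcal G\mid\mathcal E_s).$$

Realize the convergence in Lemma 6.2 almost surely. Any finite limit of rescaled peaks is a local maximum of $G$. So it equals $u^*$, and then $G(u^*)\ge0$. Conversely, if $G(u^*)>0$, there are peaks converging to $u^*$. By maximality and separation, exactly one point of $\mathcal P$ then converges to $u^*$, and all others leave every bounded set.

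It remains to exclude more distant peaks. Suppose that $x_i$ is within $\delta$ of a peak, and that another peak $p'$ has distance between $(2L+1)\delta$ and $2s+\delta$ from $x_i$. Put $s'=r-\delta$. The points of $B(p',\delta)$ show that $\Lambda_{s'}(x_i)$ has area at least $\pi\delta^2$ in the annulus of Lemma 6.1. By Markov's inequality, this has conditional probability $O(e^{-L/2})+o(1)$.

Letting $L\to\infty$, we obtain $\mathbb P_q(\mathcal G\mid\mathcal E_s)\to(\pi^2e^{-6\pi})^q$. Since $\pi s^2=\pi r^2-6\pi+o(1)$, Theorem 4.2 shows that the factorial moment is
$$(1+o(1))\big(N\pi r^2e^{-\pi r^2}\big)^q\longrightarrow e^{-qt}.$$
This proves the Poisson limit.

The same computation gives $\mathbb ES'\to e^{-t}$. As $S'\ge S$, we have $S'=S$ with probability tending to $1$. Outside $\operatorname{Cyl}(r)$ we have $S'=|\mathcal P|$. Lemma 5.1 now gives the second claim. ∎

**Lemma 6.4 (Tails).**

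1. *For $-3\log\log N\le t\le0$, we have $\mathbb P(R<r_t)\le Ce^t$.*
2. *For fixed $t\ge0$, we have $\displaystyle r_0\int_{r_t}^\infty\mathbb P(R>r)\,dr=\frac\pi4+O(e^{-t})+o(1)$.*

*Proof.* 1. Let $r=r_t$, and let $V$ be the area of the set of points at which $D_r$ embeds. By Theorem 4.2, $\mathbb EV=(1+O(\eta))Ne^{-\pi r^2}$. In $\mathbb EV^2$, pairs of disjoint disks contribute $(1+O(\eta))(\mathbb EV)^2$. Overlapping pairs contribute $O(r^{-2})\,\mathbb EV$, by Lemma 6.1. Chebyshev's inequality gives
$$\mathbb P(R<r)\le\mathbb P(V=0)=O(\eta)+O\Big(\frac1{r^2\,\mathbb EV}\Big)=O(e^t).$$

2. The lower bound follows from Proposition 5.2. If $R>r$ and $\operatorname{Cyl}(r)$ fails, there is an embedded disk of radius $r-1/r$. Then $D_{r-2/r}$ embeds at a set of points of area at least $\pi/r^2$. For $\pi r^2\le20\log N$, Theorem 4.2 and Markov's inequality bound the probability of such a disk by $CNr^2e^{-\pi r^2}$. The integral of this bound is $O(e^{-t}/r_0)$.

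For larger $r$, the probability of such a disk is at most $N^{-18}$ by monotonicity. It is also at most $\mathbb P(A\ge r^2)\le2N/r^2$. So this range contributes $O(N^{-8})$. Adding the integral of the bound in Lemma 5.1 completes the proof. ∎

## 7 Proof of the main theorems

*Proof of Theorem 2.* The unit area rescaling of $X$ has covering radius $R/\sqrt A$. Since $A/N=1+O(N^{-1/2})$ in probability, the claim follows from Theorem 6.3. ∎

*Proof of Theorem 1.* We have
$$\mathbb ER-r_0=\int_{r_0}^\infty\mathbb P(R>r)\,dr-\int_0^{r_0}\mathbb P(R<r)\,dr .$$
Multiply by $2\pi r_0$, fix $t_0>0$, and split the range of integration into three parts.

- On $[r_{-t_0},r_{t_0}]$, substitute $r=r_t$. By Theorem 6.3, the contribution tends to
$$\int_0^{t_0}\big(1-e^{-e^{-t}}\big)\,dt-\int_{-t_0}^0e^{-e^{-t}}\,dt,$$
which tends to $\gamma$ as $t_0\to\infty$.
- Below $r_{-t_0}$, the contribution is $O(e^{-t_0})+o(1)$ by Lemma 6.4(1). For $r<r_{-3\log\log N}$ we use monotonicity, which gives $\mathbb P(R<r)=O((\log N)^{-3})$.
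- Above $r_{t_0}$, the contribution is $\pi^2/2+O(e^{-t_0})+o(1)$ by Lemma 6.4(2).

Thus $2\pi r_0(\mathbb ER-r_0)\to\gamma+\pi^2/2$, and so
$$\pi(\mathbb ER)^2=\log N+\log\log N+\gamma+\frac{\pi^2}2+o(1).$$
Finally, $\mathbb ER=\mathbb E\sqrt A\cdot\mathbb E_{\mathcal H_1(\kappa)}(\operatorname{crad})$ and $(\mathbb E\sqrt A)^2=N+O(1)$. ∎

*Proof of Theorem 3.* With a single singularity we have $\operatorname{diam}\le2R$. If $S\ge2$, there are two disjoint embedded disks of radius $s$, so $\operatorname{diam}\ge2s=(2-o(1))r_0$. By Theorem 6.3, the limiting probability of $S\ge2$ tends to $1$ as $t\to-\infty$. Hence $\mathbb E\operatorname{diam}=(2+o(1))r_0$. Now rescale to unit area and use $N=2g-1$. ∎

## 8 Appendix

We prove Proposition 2.2. A small cut divides the surface into two parts, and we close up each part at a small cost in mass. By (1), the resulting pairs of surfaces have very small total mass.

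We may assume $A\le2N$. Suppose that a vertex set $U$ with $b$ leaving rectangles violates Definition 2.1. Then $b\ge1$, by strong connectivity. Implied constants in this appendix depend on $q$ but not on $K$.

### 8.1 Coloring the rectangles

The flow leaving $U$ is at most $N^2A\le2N^3$, and the flow entering $U$ is the same.

Suppose that $b'$ rectangles and $b''$ separatrices enter $U$. The number of bottom sides in $U$ minus the number of top sides in $U$ is $b-b'$. All but $O(1)$ sides consist of two separatrices, and no separatrix leaves $U$. Hence $b''=2(b-b')+O(1)$, and so $b'+b''=O(b)$.

Color each rectangle according to whether its bottom side lies in $U$. Call a separatrix *mixed* if the rectangles above and below it have different colors. A mixed separatrix either crosses the cut or lies on top of a rectangle that does. So there are $O(b)$ mixed separatrices, of total length at most $4N^3$. They divide the lists into $O(b)$ monochromatic *runs*.

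Let $n_1\le n_2$ be the sizes of the color classes. They differ from $|U|/2$ and $|U^c|/2$ by $O(b)$, so $n_1\ge Kb/3$ if $K$ is large. We fix $b$ and $n_1$ and bound the mass of these colored surfaces.

### 8.2 Freeing the heights

Cut $X$ along $J$ and along the mixed separatrices. The result is a possibly disconnected surface $Y$ with $O(b)$ labelled horizontal and vertical boundary sides. Its vertical sides correspond to the runs. Its *vertices* are the points coming from $\Sigma'$ and the right-angled corners where mixed separatrices meet $J$. We remove the condition that every list has total height $1$.

Almost surely the vertical flow on $X$ is minimal. So the vertical rays from the vertices of $Y$ end on horizontal sides. They cut $Y$ into vertical strips of total width at most $4N^3$.

Form a directed graph whose vertices are these strips. Its edges, directed from left to right, are the rays and the vertical boundary sides, the latter being edges with a free end. Their lengths form a positive flow. Any other positive flow defines a surface with the same strips and the same real periods. Flows give linear coordinates on the imaginary periods, with the same integer lattice.

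Every positive flow is a positive combination of directed cycles and simple directed paths between free ends. So these cycles and paths span all flows. Cycles do not change the total heights of the lists, and the map from flows to these $2q$ totals has rank $2q-1$. We can therefore choose $2q-1$ paths whose effects on the totals are linearly independent. We let this choice depend only on the combinatorics of the strips.

Add an amount in $(0,N^{-3})$ along each chosen path, and call the result $Y'$. The area increases by $O(1)$. From $Y'$ we recover the strips, then the paths, then the amounts, and finally $X$. So this map is injective. Its Jacobian is a nonzero integer.

Almost every $Y'$ again decomposes into horizontal rectangles. To see this, consider an interior horizontal segment between vertices. If it persisted on a set of positive measure, its relative homology class would be a combination of horizontal boundary sides. But each such side ends at a right-angled corner that belongs to no other horizontal side and not to the segment. The combination would be trivial, which is impossible because the segment has nonzero holonomy. So there is no such segment. Since every component has a vertical side, all horizontal leaves end on the vertical boundary or at vertices.

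The number of rectangles of each color is determined by the angles, so it is unchanged. Thus, at the cost of a factor $N^{O(1)}$ in mass, we may work with arrangements as in Section 8.1 in which the $\lambda_v$ are free positive variables with sum at most $q+1$. The $\zeta_v$ still satisfy the list equations, of rank $2q-1$. As in (4), the measure is $\prod_{v\notin\mathcal B}d\zeta_v\prod_vd\lambda_v$.

### 8.3 Closing up the two parts

Add a number in $(0,1)$ to $\zeta_v$ for each $v\in\mathcal B$. These numbers can be recovered from the sums along the lists. Now all $\zeta_v$ and $\lambda_v$ are free.

Fix a color. Let $R_1,\dots,R_j$ be its runs in right lists and $L_1,\dots,L_k$ its runs in left lists. Introduce new letters $u_1,\dots,u_j,u_1',\dots,u_k',P,Q$ and form the words
$$\begin{aligned}\text{right:}&\quad u_1R_1\,u_2R_2\cdots u_jR_j\ P\ u_1'\cdots u_k'\ Q,\\ \text{left:}&\quad u_1'L_1\,u_2'L_2\cdots u_k'L_k\ Q\ u_1\cdots u_j\ P.\end{aligned}$$
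Give each new letter a height in $(\theta,2\theta)$, where $\theta=N^{-5}$. Choose the new numbers $\zeta$ successively, each in an interval of length $1$, as follows.

- Choose $\zeta_{u_i}$ so that the partial sum before $R_i$ exceeds its value in the original list by an amount in $(2q,2q+1)$.
- Choose $\zeta_{u_i'}$ so that the partial sum before $L_i$ is below its value in the original list by an amount in $(2q,2q+1)$.
- Choose $\zeta_P\in(N^4,N^4+1)$.
- Choose $\zeta_Q$ so that the total sum lies in $(0,1)$.

The original partial sums at the ends of runs are $O(N^3)$. So all $\zeta_{u_i}$ and $\zeta_{u_i'}$ are $O(N^3)$, and their absolute values have sum $o(N^4)$. It follows that all proper partial sums are positive in the right word and negative in the left word.

The two broken lines with edges $(\zeta_v,\lambda_v)$ therefore bound a polygon. Gluing equal letters gives a closed translation surface with the vertices marked, and the edges form a basis of its integral relative homology. Let $X_1$ and $X_2$ be the surfaces obtained for the two colors.

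The area of such a polygon is
$$\sum_v\lambda_v\cdot(\text{right partial sum before }v-\text{left partial sum before }v).$$
The same formula gives the area of $Y'$. For old letters the bracket has changed by $O(1)$, and the new letters contribute $O(b\theta N^4)$. So the total area has increased by $O(1)$. The new parameters range over a set of volume $N^{-O(b)}$.

Almost surely, each polygon is determined by its surface, the upward ray at its lowest vertex, and its total height up to an error of $\theta/4$. Indeed, these data give an initial segment of the ray that lies in the polygon and reaches above all vertices except the highest. Drawing the horizontal rays from the marked points to this segment recovers those vertices. The last vertex and the gluing are then determined, because the edges come in equal pairs.

To recover $Y'$ from the two polygons, it suffices to know the positions of the new letters, the arrangement of the runs in the lists, the set $\mathcal B$, and the labels of the singularities on mixed separatrices. Altogether, the map to $(X_1,X_2)$ preserves Lebesgue measure locally and is at most $N^{O(b)}$-to-one.

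### 8.4 Counting

Let $I_0$ be the set of singularities of $X$ that lie on mixed separatrices, so that $|I_0|=O(b)$. Every other singularity is surrounded by rectangles of one color $c$. It reappears in $X_c$ with the same angle and label. Let $I_c$ be the set of these singularities.

Every other marked point of $X_c$ is an endpoint of a new edge. So there are $O(b)$ of them, and $N^{O(b)}$ choices for their angles. The total angle at the marked points of $X_c$ is $2\pi(n_c+O(b))$. By (1), the strata $\kappa_1,\kappa_2$ of $X_1,X_2$ satisfy
$$\frac{Z(\kappa_1)Z(\kappa_2)}{Z(\kappa)}\le C\,\frac{(n_1+O(b))!\,(n_2+O(b))!}{N!}\prod_{i\in I_0}m_i\le N^{O(b)}\binom n{n_1}^{-1}.$$

There are $N^{O(b)}$ choices for $I_0$. Each singularity in $I_1$ lies on the bottom sides of $m_i\ge2$ rectangles of the first color, so $|I_1|\le n_1/2$. Also $2\ell\le N$. For $j\le n_1/2$ we have
$$\binom\ell j^2\le\binom{2\ell}{2j}\le\binom n{n_1}.$$
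So there are at most $n\binom n{n_1}^{1/2}$ choices for $I_1$.

Combining Sections 8.2 and 8.3 with these counts, the probability of a violating set with given $b$ and $n_1$ is at most
$$N^{O(b)}\binom n{n_1}^{-1/2}.$$
Since $Kb/3\le n_1\le n/2$ and $b\le N^{1/3}$, we have $\binom n{n_1}\ge N^{Kb/6}$ for large $g$. Summing $N^{O(b)-Kb/12}$ over $n_1$ and over $b\ge1$ gives at most $N^{-M-1}$ once $K$ is large enough. This proves Proposition 2.2. ∎
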